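\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\title{Derived symmetries of moduli spaces on K3 surfaces: \\ arbitrary fields and differential forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand \A {\mathcal A}
\newcommand \C {\mathbb C}
\newcommand \E {\mathcal E}
\newcommand \G {\mathcal G}
\renewcommand \H {\mathcal H}
\newcommand \I {\mathcal I}
\renewcommand \O {\mathcal O}
\renewcommand \P {\mathbb P}
\newcommand \U {\mathcal U}
\newcommand \X {\mathcal X}
\newcommand \Z {\mathbb Z}
\newcommand \sH {\mathsf H}
\newcommand \W {\mathsf W}
\newcommand \fa {\mathfrak a}
\newcommand \pt {\mathrm{pt}}
\newcommand \at {\mathrm{at}}
\newcommand \HH {H\!H}
\newcommand \sHom {\H om}
\DeclareMathOperator \id {id}
\DeclareMathOperator \Hom {Hom}
\DeclareMathOperator \RHom {RHom}
\DeclareMathOperator \Ext {Ext}
\DeclareMathOperator \Sym {Sym}
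\DeclareMathOperator \cone {cone}
\DeclareMathOperator \rank {rank}
\DeclareMathOperator \tr {tr}
\DeclareMathOperator \ch {ch}
\DeclareMathOperator \adj {adj}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We show that over a field of any characteristic, the universal sheaf on a smooth projective $2n$-dimensional moduli space of stable sheaves on a K3 surface induces a $\P^{n-1}$-functor $F$, and hence an autoequivalence.  Twisted sheaves, complexes, and objects in the K3 category of a cubic 4-fold are allowed.

Over $\C$ we show that the formula for $RF$, where $R$ is the right adjoint, is the first of a sequence: $R(\Omega^j \otimes F(-))$ is a sum of shifts of the identity for every $j \ne n$.  We determine all the multiplicities.
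\end{abstract}

\section*{Introduction}

Let $S$ be a complex K3 surface, $F\colon D^b(S) \to D^b(S^{[n]})$ the functor whose kernel is the universal ideal sheaf, and $R$ its right adjoint.  Addington \cite[Thm.~2]{add} found that
\begin{equation} \label{addington}
RF \cong \id \oplus [-2] \oplus \dotsb \oplus [-2n+2],
\end{equation}
with a monad structure that makes $F$ a $\P^{n-1}$-functor, and obtained from this an autoequivalence of $D^b(S^{[n]})$.  He conjectured the same for every fine moduli space $M$ of stable sheaves on $S$, and proved an analogue for the variety of lines on a cubic 4-fold.  We extend \eqref{addington} in two directions: we allow any ground field, and we insert a bundle of differential forms between $R$ and $F$.

The literature on \eqref{addington} works over $\C$.  Markman and Mehrotra \cite{mm} proved it independently for $S^{[n]}$, showed that $\id$ is a summand of $RF$ for general $M$, and gave criteria for further cases.  Other proofs for $S^{[n]}$ are due to Krug \cite{krug_mckay} and to Meachan \cite{meachan}, who also treated generalized Kummer varieties.  Addington, Donovan, and Meachan \cite{adm} proved the conjecture for certain moduli spaces of torsion sheaves.

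In \S\ref{det_calc} we prove the conjecture over an arbitrary field, for the general class of moduli spaces introduced in \S\ref{setup} (Theorem \ref{main}).  The characteristic may be 2 or 3, may be less than $n$, and may divide the order of the Brauer class of $M$.  We do not lift $M$ to characteristic zero, and we assume nothing about $H^*(M,\O_M)$.

In \S\S\ref{atiyah_calc}--\ref{hilb_calc} we work over $\C$ and study $R\Omega^jF := R(\Omega^j_M \otimes F(-))$.  We show that this is a sum of shifts of the identity exactly when $j \ne n$, and we give a closed formula for the multiplicities (Theorem \ref{forms}).  For example,
\begin{align*}
n=2\colon \quad & R\Omega^1F \cong [-1]^{22}, \\
n=3\colon \quad & R\Omega^1F \cong [-1]^{22} \oplus [-3]^{22}, \qquad
R\Omega^2F \cong \id \oplus [-2]^{275} \oplus [-4].
\end{align*}
Thus if $A, A' \in D^b(S)$ are orthogonal then so are $FA$ and $\Omega^j \otimes FA'$ for all $j \ne n$.  For $0 < j < 2n$ this appears to be new even on $S^{[n]}$, where the Ext groups between tautological sheaves themselves were found by Krug \cite{krug_ext}.  We do not know whether Theorem \ref{forms} holds in every characteristic, and we do not determine $R\Omega^nF$.

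Both proofs take place on $M \times M$.  Away from the diagonal, the kernel of $FR$ is a shift of a vector bundle of rank $2n-2$, so it obeys the identities of linear algebra in that rank.  Along the diagonal these identities fail.  Markman \cite{markman} used the failure of $c_{2n} = 0$ to find a formula for the class of the diagonal.  We use the failure of Cramer's rule, and then of the Cayley--Hamilton theorem.  In both cases the discrepancy is the composition of a counit and a unit, and adjunction turns it into a decomposition of an identity map.  The outcome resembles the identity decompositions in Lauda's categorified $\mathfrak{sl}_2$ \cite{lauda}.

\paragraph{Conventions.}  We work over a field $k$.  Varieties are smooth, projective, and geometrically connected.  All operations on sheaves are derived.  Functors are Fourier--Mukai kernels and maps between them are maps of kernels, as in \cite{cw}; recall that objects and kernels have the Krull--Schmidt property.  A complex on $M$ also stands for the functor of tensoring with it.  ``Locally'' refers to the \'etale topology.

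\section{Moduli spaces in K3 categories} \label{setup}

\subsection{Definition}

\begin{defn}
A \emph{K3 category} is an admissible subcategory $\A \subset D^b(X)$, where $X$ is a variety with no odd geometric $\ell$-adic cohomology, such that the Serre functor of $\A$ is $[2]$, and $\HH^i := \Hom(\id_\A, \id_\A[i])$ has dimension $1, 22, 1$ for $i = 0, 2, 4$ and vanishes otherwise.

A \emph{moduli space} in $\A$ is a variety $M$ of dimension $2n \ge 4$, with a Brauer class $\alpha$ and an $\alpha^{-1}$-twisted perfect complex $\U$ on $X \times M$, whose geometric fibers $E_x$ lie in $\A$ and satisfy the following:
\begin{enumerate}
\item[(a)] $\Ext^i(E_x, E_{x'}) = 0$ for $i \le 0$, except that $\Hom(E_x,E_x)$ is one-dimensional.
\item[(b)] The Kodaira--Spencer map $T_xM \to \Ext^1(E_x,E_x)$ is an isomorphism.
\end{enumerate}
Its \emph{universal functor} is $F = \pi_{M*}\sHom(\U, \pi_X^*(-))\colon \A \to D^b(M,\alpha)$.  The left and right adjoints of $F$ are $L$ and $R$.
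\end{defn}

The derived category of a K3 surface is a K3 category.  So is that of a twisted K3 surface, taking $X$ to be a Brauer--Severi variety \cite{bernardara}, and so is Kuznetsov's subcategory for a cubic 4-fold \cite{kuz}.  In each case $\HH^*$ is read off from Hodge numbers, which do not depend on the characteristic.

On a K3 surface, any geometrically connected projective component of a moduli space of stable sheaves of dimension at least 4 is a moduli space in our sense \cite{langer}, \cite[Ch.~10]{huybrechts}.  The same goes for Bridgeland-stable objects, whenever their moduli space is smooth and projective.  On a surface we may replace $\U$ by $\U^\vee$, so our results apply equally to the functor with kernel $\U$, which is the one used in \cite{add}.

\subsection{The kernel of \texorpdfstring{$FR$}{FR}}

Until the end of \S\ref{monad} we take $k$ algebraically closed.  Put
\[ m = 2n-2, \]
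and let $\E$ be the relative Ext complex on $M \times M$, whose fiber at $(x,x')$ is $\RHom(E_{x'}, E_x)$.  By Serre duality $R = \pi_{X*}(\U \otimes \pi_M^*(-))[2]$, so $FR = \E[2]$, regarded as a kernel from the first factor to the second.  The next description goes back to Markman \cite{markman}.

\begin{lem} \label{local}
Away from the diagonal $\Delta$, the complex $\E[1]$ is a vector bundle of rank $m$.  Near a point of $\Delta$, the complex $\E$ is isomorphic to
\begin{equation} \label{model}
\O \xrightarrow{d_0} \O^{2n} \xrightarrow{d_1} \O
\end{equation}
in degrees $0,1,2$, where the entries of $d_0$ generate the ideal of $\Delta$, as do those of $d_1$.  Moreover $d_0$ is the contraction of $d_1$ with a section $\varpi$ of $\Lambda^2\O^{2n}$.
\end{lem}
\begin{proof}
By (a), (b), and Serre duality, the fiber of $\E$ is concentrated in degree 1 off $\Delta$, and has cohomology of dimensions $1, 2n, 1$ on $\Delta$.  So a minimal complex has the shape \eqref{model}.  The identity maps of the $E_x$ show that $d_0|_\Delta = 0$.  The derivative of $d_0$ along a vector $(0,\xi)$ is the obstruction to deforming the identity map, which is the Kodaira--Spencer class of $\xi$ up to sign.  So by (b) the entries of $d_0$ generate the ideal of $\Delta$.  Serre duality identifies $\E^\vee[-2]$ with the pullback of $\E$ under the exchange of factors, which gives the claim for $d_1$.  Finally $d_1d_0 = 0$, so exactness of the Koszul complex of $d_1$ provides $\varpi$.
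\end{proof}

Fix a point $o \in M$, and put
\[ E = E_o, \qquad B = FE = \E|_{o \times M}, \qquad N = \det(B[1]), \qquad D = \det(\E[1]). \]

\begin{lem} \label{det}
We have $D \cong N^{-1} \boxtimes N$ and $\omega_M \cong \O_M$.
\end{lem}
\begin{proof}
The untwisted line bundle $D \otimes (N \boxtimes N^{-1})$ is trivial on $o \times M$, and by Serre duality on $M \times o$.  So it is given by a homomorphism $\operatorname{Alb}(M) \to \operatorname{Pic}^0(M)_{\mathrm{red}}$, and is trivial if the component of its $\ell$-adic Chern class in $H^1 \otimes H^1$ vanishes.  By the weak Lefschetz theorem we can test this on $C \times C$, where $C \subset M$ is a smooth complete intersection curve.  There $\alpha$ is trivial by Tsen's theorem.  Since $X$ has no odd cohomology, $\ch(\U|_{X \times C})$ does not involve $H^1(C)$, and by Grothendieck--Riemann--Roch neither does $\ch(\E|_{C \times C})$.  This proves the first claim.  The second follows because $\E|_\Delta$ has cohomology sheaves $\O_M, T_M, \O_M$, so $D|_\Delta = \det T_M$.
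\end{proof}

Serre duality now gives $L \cong R[m]$, so $FL = \E[2n]$.  Write $\eta, \epsilon$ for the unit and counit of $F \dashv R$, and $\eta', \epsilon'$ for those of $L \dashv F$.  The spaces $\Hom(FR,\id)$ and $\Hom(\id,FL)$ both equal $\Hom(F,F) = H^0(\E|_\Delta) = k$.  In particular $\epsilon$ is the projection of $\E[2]$ onto its top cohomology sheaf $\O_\Delta$.  Our calculations revolve around the map
\[ \theta := \eta' \circ \epsilon\colon \E \to \O_\Delta[-2] \to \E[m]. \]

We will often use the following \emph{depth estimate}.  Suppose that near a smooth subvariety $Y$ of codimension $c$, a complex $\G$ consists of vector bundles in degrees $\ge s$.  Then $\H^i_Y(\G) = 0$ for $i < c+s$, and
\begin{equation} \label{depth}
\H^{c+s}_Y(\G) = \ker\big(\H^c_Y(\G^s) \to \H^c_Y(\G^{s+1})\big).
\end{equation}
Thus restriction to the complement of $Y$ is injective on $H^i(\G)$ for $i < c+s$, and bijective for $i < c+s-1$.

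\subsection{From \texorpdfstring{$FR$ to $RF$}{FR to RF}}

Given functors $\Xi\colon \A \to \A$, $G\colon \A \to D^b(M,\alpha)$, and $G'\colon D^b(M,\alpha) \to \A$, the adjunctions $F \dashv R$ and $G^l \dashv G$ give a bijection
\[ \rho\colon \Hom(F\,\Xi R,\ GG') \to \Hom(G^lF\,\Xi,\ G'F), \]
natural in $\Xi$.  It sends $f$ to $G^lF\,\Xi \to G^lF\,\Xi RF \xrightarrow{G^lfF} G^lGG'F \to G'F$.

\begin{lem} \label{rotate}
Take $\Xi = \id$.
\begin{enumerate}
\item[(a)] If $f$ is the horizontal composite of $u\colon F \to G[i]$ and $w\colon R \to G'[-i]$, then up to a Koszul sign, $\rho(f)$ is the composition $G^lF \to \id[i] \to G'F$ of the maps adjoint to $u$ and $w$.
\item[(b)] Let $P, Q \in D^b(M)$ and $\beta \in H^0(P \otimes Q) = \Hom(P^\vee,Q)$.  Let $\theta \otimes \beta$ be
\[ FR \xrightarrow\epsilon \id \xrightarrow\beta PQ \xrightarrow{P\eta'Q} (PF)(LQ). \]
Then $\rho(\theta \otimes \beta) = L\beta F\colon LP^\vee F \to LQF$.  In particular $\rho(\theta) = \id_{LF}$.
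\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is the interchange law.  In (b), the identity $\epsilon F \circ F\eta = \id$ cancels $\epsilon$, and then $\epsilon'L \circ L\eta' = \id$ cancels $\eta'$.
\end{proof}

Using $L \cong R[m]$ we regard these as maps $RP^\vee F \to RQF$.

\section{Determinant calculation} \label{det_calc}

Our first result is this:

\begin{thm} \label{main}
Let $M$ be a $2n$-dimensional moduli space in a K3 category $\A$ over an arbitrary field, and let $F$ be its universal functor.
\begin{enumerate}
\item[(a)] There is a class $h \in H^2(M,\O_M)$ such that the maps $\id[-2i] \to RF$ adjoint to $h^i\colon F[-2i] \to F$ give an isomorphism
\[ \id \oplus [-2] \oplus \dotsb \oplus [-2n+2] \xrightarrow\cong RF. \]
\item[(b)] $F$ is a $\P^{n-1}$-functor with $H = [-2]$, and its $\P$-twist is an autoequivalence of $D^b(M,\alpha)$.
\end{enumerate}
\end{thm}

After a preliminary construction in \S\ref{powers}, we find a formula for $\theta$ in \S\ref{cramer_sec}.  In \S\ref{cancel} we deduce that $RF \cong \id \otimes V$ for a quotient $V$ of $H^*(M,\O_M)$, and in \S\ref{monad} we identify $V$.

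\subsection{Divided powers of a complex} \label{powers}

Let $C = (C^0 \to C^1 \to C^2)$ be a complex of vector bundles, possibly twisted.  Form the graded-commutative algebra
\[ \Gamma C = \Gamma^*(C^0) \otimes \Lambda^*(C^1) \otimes \Sym^*(C^2), \]
where the first factor is the divided power algebra.  Extend the differential as a derivation with $d(u^{(i)}) = u^{(i-1)}du$ for $u \in C^0$.  Giving $C$ weight 1, let $\Gamma^jC$ be the subcomplex of weight $j$; it lies in degrees $\ge 0$.

This is functorial in $C$, and $\Gamma(C \oplus C') = \Gamma C \otimes \Gamma C'$.  If $C'$ is $\O \xrightarrow{1} \O$, in degrees $0,1$ or in degrees $1,2$, then $\Gamma^jC'$ is again $\O \xrightarrow{1} \O$ for each $j>0$.  So in local calculations we may discard contractible summands of $C$.  The diagonal $C \to C \oplus C$ induces chain maps $\partial\colon \Gamma^{j+1}C \to \Gamma^jC \otimes C$, which satisfy
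\begin{equation} \label{leibniz}
\partial(u^{(j+1)}) = u^{(j)} \otimes u, \qquad
\partial(zc) = z \otimes c + \partial(z)\cdot(c \otimes 1)
\end{equation}
for $u \in C^0$, $z \in \Gamma^jC$, and $c \in C$.

\subsection{Main calculation: Cramer's rule} \label{cramer_sec}

On $M \times M$, let $\X = \sHom(\pi_1^*B, \pi_2^*B)$.  Composition of morphisms $E_{x'} \to E_x \to E$ gives a map $\E \otimes \pi_1^*B \to \pi_2^*B$, or equivalently
\[ \mu\colon \E \to \X. \]
Let $U = (M \setminus o) \times (M \setminus o)$.

\begin{prop} \label{cramer}
There are classes $\Phi \in H^m(M \times M, \O)$ and $\psi \in H^m(M \times M, \X^\vee \otimes \E)$ with the following properties.
\begin{enumerate}
\item[(a)] $\theta = \Phi \cdot \id_\E + \psi \circ \mu$.
\item[(b)] On $U$, the composition $\pi_2^*B \xrightarrow\psi \E \otimes \pi_1^*B[m] \xrightarrow\mu \pi_2^*B[m]$ is $\pm\Phi \cdot \id$.
\end{enumerate}
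\end{prop}

\begin{proof}
We work on $U$ until the last step.

\emph{Step 1: construction.}  On $U$, the complex $\X$ is the bundle of maps between two bundles of rank $m$.  Represent $\mu$ by a chain map $C \to \X$, where $C$ is a locally free resolution of $\E$.  By Lemma \ref{local} we may truncate $C$ to a complex of vector bundles in degrees $0,1,2$.  The determinant and the adjugate of a matrix are polynomials of degrees $m$ and $m-1$ with integer coefficients, hence are linear maps on divided powers.  So using Lemma \ref{det} we get chain maps
\[ \det\colon \Gamma^mC \to \Gamma^m\X \to D, \qquad
\adj\colon \Gamma^{m-1}C \to \Gamma^{m-1}\X \to D \otimes \X^\vee. \]

Away from $\Delta$ we have $\Gamma^mC \cong D[-m]$, while $\Gamma^{m+1}C$ is exact.  Since $\Delta$ has codimension $2n = m+2$, the depth estimate gives
\[ \tau_{\le m}\Gamma^mC = D[-m], \qquad \tau_{<2n}\Gamma^{m+1}C = 0. \]
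Let $\iota\colon D[-m] \to \Gamma^mC$ be the resulting map, and put
\[ \Phi = \det \circ\, \iota, \qquad \psi = (\adj \otimes 1) \circ \partial \circ \iota. \]
By the first formula in \eqref{leibniz}, statement (b) is the linearization of the matrix identity $f \circ \adj(f) = \det(f) \cdot \id$, composed with $\iota$.

Now consider
\begin{align*}
g&\colon D[-m] \otimes C \xrightarrow{\iota \otimes 1} \Gamma^mC \otimes C \longrightarrow \Gamma^{m+1}C, \\
g'&\colon \Gamma^{m+1}C \xrightarrow{\ \partial\ } \Gamma^mC \otimes C \xrightarrow{\det \otimes 1} D \otimes C.
\end{align*}
The derivative of the determinant is the adjugate; that is, $\det(zc) = \langle \adj z, \mu c\rangle$ for $z \in \Gamma^{m-1}C$ and $c \in C$.  So the second formula in \eqref{leibniz} gives
\begin{equation} \label{gg}
g'g = \Phi \cdot \id_\E + \psi \circ \mu,
\end{equation}
where we cancel $D$ and absorb any sign into $\psi$.

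\emph{Step 2: $g'g$ is a multiple of $\theta$.}  The source of $g$ has cohomology in degrees $\le 2n$, and its target in degrees $\ge 2n$.  So $g$ factors through a map of sheaves
\[ \bar g\colon D \otimes \H^2(\E) \to \H^{2n}(\Gamma^{m+1}C). \]
Hence $g'g = s \circ \epsilon$, where $s\colon \O_\Delta \to \E[2n]$ is induced by $g'\bar g$.  By duality for the diagonal,
\[ \Hom_U(\O_\Delta, \E[2n]) = H^0(M \setminus o,\ \E|_\Delta) = H^0(M \setminus o,\ \O) = k, \]
so $s$ is a scalar multiple of $\eta'$.

\emph{Step 3: the scalar is not zero.}  We show that $\bar g \ne 0$, and that $g'$ is injective on $\H^{2n}_\Delta(\Gamma^{m+1}C) = \H^{2n}(\Gamma^{m+1}C)$.  Work near a point of $\Delta$, with $C$ replaced by \eqref{model}.  Let $u$ and $w$ generate $C^0$ and $C^2$.

In degree 0 the map $g'$ is $u^{(m+1)} \mapsto \det(\mu u) \otimes u$.  This is an isomorphism of line bundles, because at our point $\mu u$ is a non-zero multiple of the identity.  So the injectivity follows from \eqref{depth}.

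For $\bar g$, choose the sign of $\varpi$ in Lemma \ref{local} so that $d\varpi = du \cdot w$.  The divided powers $\varpi^{(i)} \in \Lambda^{2i}C^1$ exist in every characteristic, their coefficients being Pfaffians, and $d\varpi^{(i)} = \varpi^{(i-1)}d\varpi$.  Therefore
\[ z = \sum_{i=0}^{n-1} (-1)^i\, u^{(i)}\, \varpi^{(n-1-i)}\, w^i \]
is a cycle of degree $m$ in $\Gamma^mC$: the terms of $dz$ cancel in pairs.  It defines a local section $[z]$ of $\H^m(\Gamma^mC) = D$, and $\bar g([z] \otimes w) = [zw]$.  Every boundary vanishes at our point, since the differential does.  But the coefficient of $u^{(n-1)}w^n$ in $zw$ is $\pm 1$.  So $\bar g \ne 0$.

After rescaling $\Phi$ and $\psi$, equation \eqref{gg} gives (a) on $U$.

\emph{Step 4: extension.}  The complement of $U$ consists of the point $(o,o)$, of codimension $4n$, and two strata of codimension $2n$.  By Lemma \ref{local}, the complexes
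\[ \O, \qquad \X^\vee \otimes \E = \pi_1^*B \otimes \pi_2^*B^\vee \otimes \E, \qquad \E^\vee \otimes \E \]
are represented by vector bundles in degrees $\ge -2$ near $(o,o)$, and in degrees $\ge 0$ near the other two strata.  Since $m+2 = 2n \le 4n-2$, restriction to $U$ is bijective on $H^m$ of each of them.  So $\Phi$, $\psi$, and the identity (a) extend to $M \times M$.
\end{proof}

\subsection{Cancellation} \label{cancel}

We now remove the term $\psi \circ \mu$ by moving the point $o$.  Let $\sH = H^*(M,\O_M)$, which acts on $F$ and hence on $RF$.  Write $\Phi = \sum a_s \boxtimes b_s$ with $a_s, b_s \in \sH$ homogeneous.  Let
\[ \Xi = E \otimes \RHom(-,E)^*, \]
and let $\nu\colon \id \to \Xi$ be the coevaluation map.  Then $F\,\Xi R = \X[2]$ and $F\nu R = \mu[2]$.  Applying $\rho$ to Proposition \ref{cramer}(a) and using Lemma \ref{rotate}, we get
\begin{equation} \label{identity}
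\id_{RF} = \sum_s \pm (a_s\eta) \circ (\epsilon' b_s) + \rho(\psi) \circ RF\nu.
\end{equation}
Each term of the sum factors through a shift of $\id$, and the last term factors through $RF\,\Xi$.

The right adjoint of $\Xi$ is $E \otimes \RHom(E,-)$, and $E$ is indecomposable.  So if $K$ is a summand of $RF\,\Xi$, then the right adjoint of $K$ sends every object to a sum of shifts of $E = E_o$.  On the other hand, condition (a) of the definition shows that $E_x$ is not a shift of $E_o$ for $x \ne o$.  This has two consequences.

First, suppose that $K$ is an indecomposable summand of $RF$ which is not a shift of $\id$.  By \eqref{identity} and Krull--Schmidt, it is a summand of $RF\,\Xi$ for every choice of $o$.  Then its right adjoint vanishes, which is absurd.  Hence
\[ RF \cong \id \otimes V, \qquad V := \Hom^*(\id,RF)/\Hom^*(\id,RF)\,\HH^{>0}. \]
Here $V$ is a non-zero graded $\sH$-module.  It contains the class $1$ of $\eta$, and $\epsilon'$ induces a functional $\lambda\colon V \to k[-m]$.

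Second, no shift of $\id$ is a summand of $RF\,\Xi$, so the last term of \eqref{identity} acts on $V$ by zero.  Thus
\[ v = \sum_s \pm\lambda(b_sv)\, a_s \cdot 1 \qquad \text{for all } v \in V. \]
It follows that $V = \sH \cdot 1$ is a quotient ring of $\sH$, and then that
\begin{equation} \label{nondeg}
\text{the image of $\Phi$ in $V \otimes V$ is a non-degenerate tensor.}
\end{equation}
In particular $V^0$ and $V^m$ are one-dimensional, and $V^i = 0$ for $i > m$.

\subsection{Monad structure} \label{monad}

\begin{lem} \label{generated}
There is an $h \in \sH^2$ such that $V = k[h]/h^n$.
\end{lem}
\begin{proof}
For a sum $A$ of shifts of $E$, write
\[ \overline A = \Hom^*(E,A)/\Hom^*(E,A)\Ext^{>0}(E,E). \]
Thus $\overline{RFE} = V$.  Pushing the evaluation map $\U \otimes \pi_M^*B \to \pi_X^*E$ down to $X$ gives an $\sH$-linear map
\[ e\colon RFE[-2] \to E \otimes \sH. \]
It induces an $\sH$-linear map $\bar e\colon V[-2] \to \sH$.  Put $h = \bar e(1)$, so that the image of $\bar e$ is $h\sH$.  Note that $Fe$ is the pushforward along $\pi_2$ of $\mu\colon \E \otimes \pi_1^*B \to \pi_2^*B$.

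Let $i>0$, and let $\xi$ be a functional on $V^i$ that vanishes on $hV^{i-2}$.  We will show that $\xi = 0$.  Then $V$ is generated by $h$, and the lemma follows because the top degree of $V$ is $m$.

Regard $\xi$ as a functional on $\sH$.  Then $\xi\bar e = 0$, so all components of $\xi e\colon RFE[-2] \to E[-i]$ lie in $\Ext^{>0}(E,E)$.  Next, the two maps in Proposition \ref{cramer}(b) are elements of
\[ \Ext^m(\pi_2^*B,\pi_2^*B) = \bigoplus_l \sH^l \otimes \Ext^{m-l}(B,B) \]
which agree on $U$.  We may assume $i \le m$.  By the depth estimate, restriction to $M \setminus o$ is injective on $\sH^i$.  It is injective on $\Ext^{m-i}(B,B)$ as well, because $B^\vee \otimes B$ lies in degrees $\ge -2$ and $m-i < 2n-2$.  So the components with $l=i$ agree on all of $M \times M$.

Applying $\xi$, we find that the class $c = (\xi \otimes 1)\Phi \in \sH^{m-i}$ acts on $B$ by a map that factors through $F(\xi e)$.  So $c \cdot \id_B$ is a sum of terms $Fr \circ f$, with $r \in \Ext^{>0}(E,E)$ and $f \in \Hom^*(B,B)$.  Under
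\[ \Hom^*(B,B) = \Hom^*(E,RFE) = \Ext^*(E,E) \otimes V \longrightarrow V \]
such terms go to zero, whereas $c \cdot \id_B$ goes to the image of $c$.  So $c$ vanishes in $V$, and \eqref{nondeg} gives $\xi = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Over $\bar k$, the map in (a) is a map between sums of shifts of $\id$.  By Lemma \ref{generated} it is invertible modulo $\HH^{>0}$, hence is invertible.  This applies to any $h$ with non-zero image in $V^2$.  We can choose such an $h$ defined over $k$, and then the map is defined and invertible over $k$.

For (b), the map $RF[-2] \hookrightarrow RFRF \xrightarrow{R\epsilon F} RF$ is multiplication by $h$.  So it carries each summand of $RF$ except the last identically onto the next one.  Moreover $R \cong L[-2n+2]$, since $\omega_M$ is trivial.  Together with (a), these are the conditions defining a $\P^{n-1}$-functor \cite[Def.~3.1]{add}.  For such a functor the twist $\cone(\cone(FR[-2] \to FR) \to \id)$ is an equivalence \cite[Thm.~3]{add}.  A complete proof for enhanced categories is given by the two main theorems of \cite{al}, whose extra hypothesis $\Hom(\id, H^i[-1]) = 0$ for $i \ge 1$ holds because $\HH^{<0} = 0$.
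\end{proof}

\section{Atiyah class calculation} \label{atiyah_calc}

From now on $k = \C$, and $M$ is deformation equivalent to the Hilbert scheme $S^{[n]}$ of a K3 surface.  This holds for the usual moduli spaces of stable sheaves and complexes on K3 surfaces and cubic 4-folds \cite{yoshioka, bm, blmnps}.  Put
\[ [i]_t = \frac{t^i - t^{-i}}{t - t^{-1}}, \qquad
P_d(t) = \sum_i b_i(S^{[d]})\,t^{i-2d}, \qquad
Q_j(t) = \sum_q h^{j,q}(M)\,t^{q-n}, \]
with $P_0 = 1$ and $P_d = 0$ for $d<0$.

\begin{thm} \label{forms}
Let $M$ be a moduli space in a K3 category $\A$ over $\C$, deformation equivalent to $S^{[n]}$, and let $F$ be its universal functor.
\begin{enumerate}
\item[(a)] For every $j \ne n$ there is an isomorphism
\[ R\Omega^jF \cong \bigoplus_q \id[-q]^{\oplus v_{j,q}}, \]
where $v_{j,q} = v_{2n-j,q}$, and $v_{j,q} = 0$ if $j+q$ is odd.
\item[(b)] For $0 \le j < n$ the multiplicities are given by
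\[ \sum_q v_{j,q}\,t^{q-n+1} = [n-j]_t \sum_{l \ge 1} P_{n-l(n-j)}(t) - \sum_{i=1}^j [i]_t\, Q_{j-i}(t). \]
\item[(c)] If $\A$ is the derived category of a K3 surface, then $R\Omega^nF$ is not a sum of shifts of the identity.
\end{enumerate}
\end{thm}

For $j=0$ the right-hand side of (b) is $[n]_t$, so we recover \eqref{addington}.  Parts (a) and (c) are proved in this section, and (b) in the next.

\subsection{The Cayley--Hamilton class}

Let $\at\colon \E \to \E \otimes \Omega^1_{M \times M}[1]$ be the Atiyah class, scaled so that $\tr\exp(\at) = \ch(\E)$.  In the twisted case we lift $\alpha$ to a $\mu_r$-gerbe, which is \'etale over $M$, and take Atiyah classes there.  Define
\[ \kappa = \sum_{i=0}^m c_{m-i}(-\E^\vee)\,\at^i \ \in\ \Ext^m(\E,\ \E \otimes \Omega^m_{M \times M}). \]
Let $\sigma$ be a symplectic form on $M$.  We identify $\Omega^1_M$ with the conormal bundle of $\Delta$, so $\Omega^m_M \subset \Omega^m_{M \times M}|_\Delta$.

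\begin{prop} \label{ch}
We have $\kappa = \theta \otimes \beta$, where $\beta$ is a non-zero multiple of $\sigma^{n-1} \in H^0(\Omega^m_M)$.
\end{prop}
\begin{proof}
We use the description of the Cayley--Hamilton polynomial as a partial trace, as in \cite{procesi}.  Consider
\[ \frac{1}{m!} \sum_{\tau \in \mathfrak S_{m+1}} \tau \circ (\at^{\otimes m} \otimes 1)\colon\ \E^{\otimes(m+1)} \to \E^{\otimes(m+1)} \otimes \Omega^m_{M \times M}[m], \]
and take the trace over the first $m$ factors.  If the cycle of $\tau$ through the last factor has length $i+1$ then it contributes $\at^i$, and any other cycle, of length $l$, contributes $\tr(\at^l)$.  Since
\begin{equation} \label{newton}
\exp\Big(\sum_{l \ge 1} \tr(\at^l)/l\Big) = c(-\E^\vee),
\end{equation}
the result is $\kappa$.

The sum over $\tau$ factors through $\Sym^{m+1}\E$, which vanishes off $\Delta$ by Lemma \ref{local}.  This gives a lift of $\kappa$ to cohomology with supports in $\Delta$, by a construction that commutes with smooth pullback.  By the depth estimate, $\H^i_\Delta(\E^\vee \otimes \E) = 0$ for $i<m$.  For $i=m$, formula \eqref{depth} identifies it locally with the part of $\H^{2n}_\Delta(\O)$ killed by the entries of $d_0$ and $d_1$.  This is a line bundle on $\Delta$, generated by $\theta$.  So our lift is $\theta \otimes \beta$ for a unique section $\beta$ of $\Omega^m_{M \times M}|_\Delta$, which can be computed locally.

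In Lemma \ref{local}, the linear parts of $d_0$ and $d_1$ in the normal directions are invertible, so $\varpi$ is non-degenerate near $\Delta$.  Choose a frame of $\O^{2n}$ in which $\varpi$ is constant.  Then the entries of $d_1$ are constant linear combinations of those of $d_0$.  So \eqref{model} is pulled back along the smooth map to $\mathbb A^{2n}$ given by $d_0$, whose fiber over 0 is $\Delta$.  Hence $\beta$ lies in the $m^\text{th}$ exterior power of the conormal bundle.  That is, $\beta \in H^0(\Omega^m_M) = \C\,\sigma^{n-1}$.

Suppose that $\beta = 0$, so $\kappa = 0$.  Writing $c_i$ for $c_i(-\E^\vee)$, we get from \eqref{newton} Newton's identities
\[ (m+1)c_{m+1} = \tr(\kappa\,\at), \qquad (m+2)c_{m+2} = \tr(\kappa\,\at^2) + c_{m+1}c_1, \]
and thus $c_{2n} = 0$.  But $c_{2n}$ restricts on $\Delta$ to $c_{2n}(\Omega^1_M)$, whose degree is the Euler number $e(M) > 0$.
\end{proof}

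\subsection{Splitting of \texorpdfstring{$R\Omega^jF$}{R Omega F}} \label{split}

Let $\Omega = \bigoplus_j \Omega^j_M[j]$.  This is a commutative algebra in $D^b(M)$, and the projection to $\Omega^{2n}_M[2n] \cong \O_M[2n]$ makes it self-dual up to an even shift.  So $\beta$, regarded as a class in $H^*(\Omega \otimes \Omega)$, defines an operator on $\Omega$.

Let $\Lambda\colon \Omega^{j+2} \to \Omega^j$ be contraction with the bivector dual to $\sigma$, normalized so that
\begin{equation} \label{sl2}
\Lambda\sigma - \sigma\Lambda = n-j \quad \text{on } \Omega^j.
\end{equation}
The conormal form $\sigma^n$ defines a non-zero multiple of the identity operator.  Applying $\Lambda$ to it in the first factor gives a non-zero multiple of the conormal form $\sigma^{n-1}$.  So $\beta$ defines a non-zero multiple of $\Lambda$.

Let $a\colon F \to \Omega^1F[1]$ be the Atiyah class of the kernel of $F$ along $M$.  Give it bidegree $(1,1)$, and give $H^q(\Omega^j)$ bidegree $(j,q)$.  We get a ring homomorphism
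\[ H^*(M,\C)[a] \to \Hom^*(F,\Omega F). \]
Since $M$ has no odd cohomology, its image lies in even degrees, and no Koszul signs arise below.  By adjunction and self-duality, each homogeneous $u \in H^*(M,\C)[a]$ gives graded maps
\[ \eta_u\colon \id \to R\Omega F, \qquad \epsilon'_u\colon R\Omega F \to \id, \]
and $\epsilon'_u \circ \eta_w \in \HH^*$ depends only on the product $uw$.  We denote it by $\lambda(uw)$.

Now $\E$ is the convolution of the kernel of $F$ on the second factor with its dual on the first, so $\at = 1 \otimes a - a \otimes 1$.  Use the K\"unneth formula to write
\begin{equation} \label{kunneth}
\sum_{i=0}^m c_{m-i}(-\E^\vee)\,(1 \otimes a - a \otimes 1)^i = \sum_s w_s \otimes u_s,
\end{equation}
with $w_s, u_s \in H^*(M,\C)[a]$ bihomogeneous.  Applying $\rho$ to Proposition \ref{ch} and using both parts of Lemma \ref{rotate}, we obtain
\begin{equation} \label{Lambda}
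R\Lambda F = c \sum_s \eta_{w_s} \circ \epsilon'_{u_s}
\end{equation}
for a constant $c \ne 0$.

\begin{proof}[Proof of Theorem \ref{forms}(a)]
By \eqref{Lambda}, the map $R\Lambda F\colon R\Omega^{j+2}F \to R\Omega^jF$ factors through a sum of copies of $\id[-q]$, one for each $w_s$ of bidegree $(j,q)$; for these $j+q$ is even.  If $j<n$ then $\Lambda\sigma$ is invertible on $\Omega^j$, by \eqref{sl2} and the representation theory of $\mathfrak{sl}_2$.  So $R\Lambda F$ is a split epimorphism, and Krull--Schmidt gives the claim.  If $j>n$, use $\Omega^j \cong \Omega^{2n-j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}(c)]
For $A, A' \in \A$, Riemann--Roch gives
\[ \sum_j (-1)^j \chi(FA,\ \Omega^j \otimes FA') = e(M) \cdot \rank FA \cdot \rank FA'. \]
The right-hand side is a bilinear form of rank exactly 1, since $\rank FE = -m \ne 0$.  If $R\Omega^nF$ were a sum of shifts of the identity, then by (a) the left-hand side would be a multiple of $\chi(A,A')$.  But on a K3 surface this form has rank at least 3.
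\end{proof}

\section{Hilbert scheme calculation} \label{hilb_calc}

It remains to prove Theorem \ref{forms}(b).  In \S\ref{reduce} we reduce to the Hilbert scheme.  In \S\ref{trace} we express the multiplicities by a trace on its cohomology, which we evaluate in \S\S\ref{fock}--\ref{theta}.  Write $R\Omega^jF = \id \otimes V_j$ for $j<n$, so $v_{j,q} = \dim V_j^q$.

\subsection{Reduction to \texorpdfstring{$S^{[n]}$}{S[n]}} \label{reduce}

The unit $\O \to \E|_\Delta$ is split by $\mu$ followed by a multiple of the trace on $B$, whose rank is non-zero.  Dually the projection $\E|_\Delta \to \O[-2]$ is split.  So $\E|_\Delta \cong \O \oplus T_M[-1] \oplus \O[-2]$, and
\[ \HH^* \otimes V_j = \Hom^*(F,\Omega^jF) = H^*(\Omega^j) \oplus H^{*-1}(T_M \otimes \Omega^j) \oplus H^{*-2}(\Omega^j). \]
Thus the $v_{j,q}$ are determined by the numbers $h^q(T_M \otimes \Omega^j)$, and by (a) these vanish when $j+q$ is even.  Cohomology concentrated in degrees of one parity has constant dimension under small deformations.  So at $M$ these numbers take their generic values on the relevant connected component of the moduli space of marked hyperk\"ahler manifolds, which is smooth.  The same is true at $S^{[n]}$.

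We may therefore assume that $M = S^{[n]}$, and that the kernel of $F$ is the ideal sheaf $\I$ of the universal subscheme $\mathcal Z$.

\subsection{A trace formula} \label{trace}

For $\omega \in H^2(S)$ let $G_i(\omega) = \pi_{M*}(\ch_{i+2}(\O_{\mathcal Z}) \cdot \pi_S^*\omega)$.  Choose a holomorphic 2-form $\sigma_S$ with $\int \sigma_S\bar\sigma_S = 1$, and take $\sigma = G_0(\sigma_S)$.

\begin{lem} \label{lambda}
There is a constant $c'$ such that whenever $\phi \in H^*(M,\C)$ and $\phi a^i$ has bidegree $(2n,m)$, we have
$\lambda(\phi a^i) = c' \cdot i! \int_M \phi\, G_i(\bar\sigma_S)$.
\end{lem}
\begin{proof}
Take a point $s \in S$ and a basis $\xi_1, \xi_2$ of $T_sS = \Ext^1(\O_s,\O_s)$.  The isomorphism $L \cong R[m]$ comes from Serre duality.  So the Serre trace of a map $f\colon F\O_s \to F\O_s[2n]$ equals that of $\epsilon' \circ Rf \circ \eta\colon \O_s \to \O_s[2]$.  Taking $f = \phi a^i \circ F(\xi_1\xi_2)$, we see that $\lambda(\phi a^i)$ is a fixed multiple of $\int_M \phi \tr(a^i F(\xi_1\xi_2))$.

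The Atiyah class of $\I$ on $S \times M$ is a sum $a + a_S$ of commuting components, and $F\xi_l$ is the contraction of $a_S$ with $\xi_l$, up to a fixed scalar.  The part of $\ch_{i+2}(\I)$ of degree 2 in $\Omega_S$ is $\tr(a^ia_S^2)/(2 \cdot i!)$.  Restrict it to $s \times M$ and contract with $\xi_1 \wedge \xi_2$.  On one hand this gives a fixed multiple of $\tr(a^iF(\xi_1\xi_2))/i!$.  On the other hand it picks out the K\"unneth component along $\sigma_S$, which is $-G_i(\bar\sigma_S)$.
\end{proof}

Introduce variables $p, y, t$, and put
\[ \gamma = yt, \qquad \delta = y/t. \]
On $\bigoplus_n H^*(S^{[n]},\C)$ let $\mathsf g$ act by $p^ny^{j-n}t^{q-n}$ on $H^{j,q}(S^{[n]})$.  Let $\W$ act on $H^*(S^{[n]},\C)$ by the correspondence $\sum_{i \le 2n} c_i(-\E^\vee)$, from the second factor to the first.  Define
\[ T = \tr\Big( \mathsf g\ \W\ G_0(\sigma_S) \sum_{i \ge 0} (1-\gamma)^i\, i!\, G_i(\bar\sigma_S) \Big), \]
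where cohomology classes act by multiplication.

\begin{lem} \label{T}
For each $n \ge 2$ there is a constant $c''$ such that for all $j<n$, the number $(n-j)v_{j,q}$ is $c''$ times the coefficient of $p^ny^{j-n}t^{q-n}$ in $(1-y^2)T$.
\end{lem}
\begin{proof}
Let $\tau_{j,q}$ be the trace of $\Lambda\sigma$ on $V_j^q$.  By \eqref{sl2} we have $(n-j)v_{j,q} = \tau_{j,q} - \tau_{j-2,q}$.  By \eqref{Lambda} we have $\tau_{j,q} = c\sum \lambda(\sigma w_su_s)$, summed over those $s$ for which $w_s$ has bidegree $(j,q)$.  Now weight the first factor of \eqref{kunneth} by $p^ny^{j-n}t^{q-n}$ and multiply the two factors together.  Then $1 \otimes a - a \otimes 1$ becomes $(1-\gamma)a$.  So by Lemma \ref{lambda}, $\tau_{j,q}$ is $cc'$ times the coefficient of $p^ny^{j-n}t^{q-n}$ in $T$.  (The Chern classes other than $c_{m-i}$ contribute nothing to the $i^\text{th}$ term of $T$, for degree reasons.)
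\end{proof}

\subsection{Fock space} \label{fock}

We evaluate $T$ by the method of Carlsson and Okounkov \cite{co}; see also Qin and Yu \cite{qy}.  We need three known results, stated with the sign conventions of \cite{lqw}.

First, by Nakajima \cite{nakajima} and Grojnowski \cite{grojnowski}, $\bigoplus_n H^*(S^{[n]},\C)$ is the Fock space of operators $\fa_r(\omega)$, for $r \ne 0$ and $\omega \in H^*(S)$, with
\[ [\fa_r(\omega), \fa_{-r}(\omega')] = -r \int_S \omega\omega' \]
and all other brackets zero.  Conjugation by $\mathsf g$ multiplies $\fa_{-r}(\omega)$ by $p^ry^{j-1}t^{q-1}$ when $\omega \in H^{j,q}(S)$.  In particular
\[ Z := \tr \mathsf g = \prod_{r \ge 1} \frac{1}{(1-p^r)^{20}(1-p^r\gamma)(1-p^r/\gamma)(1-p^r\delta)(1-p^r/\delta)}. \]

Second, put $\omega(z) = \sum_{r \ne 0} \fa_{-r}(\omega)z^r$.  Then for $\omega \in H^2(S)$, multiplication by $G_i(\omega)$ is the constant term of
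\[ -\omega(z)\,\pt(z)^{i+1}/(i+1)!. \]
This is the formula of Li, Qin, and Wang \cite[Thm.~4.6]{lqw}.  We have simplified it using $K_S = 0$, $c_2(S)\,\omega = 0$, and the fact that the pushforward of $\omega$ along a small diagonal is the sum of the terms $\pt \otimes \dotsb \otimes \omega \otimes \dotsb \otimes \pt$.

Third, by \cite[Thm.~1]{co}, applied to the trivial line bundle with its scaling action, $\W$ is the part of
\[ \exp\Big(-\sum_{r>0} \frac{\fa_{-r}(1)}{r}\Big) \exp\Big(\sum_{r>0} \frac{\fa_r(1)}{r}\Big) \]
that preserves $n$.  (We have conjugated by $(-1)^n$, which does not affect that part.  The signs can be checked when one subscheme is empty, against Lehn's formula \cite{lehn} for $c(\O^{[n]})$.)  Inside $T$ we may replace $\W$ by this whole operator, and we do so.  It commutes with $\fa_r(\omega)$ for $\omega \in H^2(S)$, and $[\fa_r(\pt),\W] = \W$ for all $r \ne 0$.  Since $\W - 1$ strictly lowers $j-n$, we have $\tr(\mathsf g\W) = Z$.

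Write $\langle O \rangle = \tr(\mathsf g\W O)/Z$.  Moving one operator once around the trace gives
\[ \langle O\,\fa_{-r}(\pt) \rangle = \frac{-\langle O \rangle}{1-p^r\gamma}, \qquad
\langle \fa_{-r}(\sigma_S)\,\fa_r(\bar\sigma_S) \rangle = \frac{-rp^r\delta}{1-p^r\delta}, \]
the first for any $O$ commuting with $\fa_{-r}(\pt)$.  Likewise $\langle \fa_{-r}(\sigma_S)\fa_{r'}(\bar\sigma_S) \rangle = 0$ for $r \ne r'$.  All fractions are expanded as power series in $p$.  Thus in $T$ we may replace each $\fa_{-r}(\pt)$ by the scalar $-1/(1-p^r\gamma)$.  Then $G_0(\sigma_S)$ becomes $\sum_{r \ne 0} \fa_{-r}(\sigma_S)/(1-p^{-r}\gamma)$, and the sum over $i$ becomes the constant term of
\begin{equation} \label{log}
\frac{\bar\sigma_S(z)}{1-\gamma}\, \log\Big( (1-\gamma) \sum_{r \in \Z} \frac{z^r}{1-p^r\gamma} \Big).
\end{equation}
The logarithm is taken in the ring of power series in $z$ and $p/z$.

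Now let
\[ \vartheta(z) = (z^{1/2} - z^{-1/2}) \prod_{r \ge 1} \frac{(1-p^rz)(1-p^r/z)}{(1-p^r)^2}, \]
and recall Kronecker's identity \cite{weil}:
\begin{equation} \label{kronecker}
\sum_{r \in \Z} \frac{z^r}{1-p^r\gamma} = -\frac{\vartheta(\gamma z)}{\vartheta(\gamma)\vartheta(z)}.
\end{equation}
It shows that for $r \ne 0$, the coefficient of $z^r$ in the logarithm in \eqref{log} is $(1-\gamma^r)/(r(1-p^r))$.  Therefore
\begin{equation} \label{T_sum}
T = Z \sum_{r \ne 0} \frac{1-\gamma^r}{1-\gamma} \cdot \frac{p^{2r}\delta/\gamma}{(1-p^r)(1-p^r\delta)(1-p^r/\gamma)}.
\end{equation}

\subsection{Theta functions} \label{theta}

Multiplied by $1-y^2 = 1-\gamma\delta$, the last fraction in \eqref{T_sum} is
\[ \frac{\delta}{1-\delta}\Big( \frac{1}{1-p^r\delta} - \frac{1}{1-p^r} \Big) + \frac{\gamma\delta}{1-\gamma}\Big( \frac{1}{1-p^r/\gamma} - \frac{1}{1-p^r} \Big). \]
If we multiply the first bracket by $1-\gamma^r$ and sum over $r \ne 0$, we get
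\[ \Sigma = \sum_{r,l \ge 1} p^{rl}\big( (1-\gamma^{-r})(1-\delta^{-l}) - (1-\gamma^r)(1-\delta^l) \big). \]
The second bracket gives the same sum with $\delta$ replaced by $1/\gamma$, and this vanishes on exchanging $r$ and $l$.  Put $\Pi = \prod_{r \ge 1}(1-p^r)^{-24}$, and expand coefficients of powers of $p$ as Laurent series in $y$.  Then
\begin{equation} \label{KY}
\frac{\Pi}{\vartheta(\gamma)\vartheta(\delta)} = \frac{yZ}{(1-\gamma)(1-\delta)} = Z\sum_{i \ge 1} [i]_t\,y^i,
\end{equation}
and we have shown that $t(1-y^2)T = \Pi\,\Sigma/(\vartheta(\gamma)\vartheta(\delta))$.

Let
\[ \zeta(z) = \frac{z\vartheta'(z)}{\vartheta(z)} = \frac{z+1}{2(z-1)} - \sum_{r,l \ge 1} p^{rl}(z^r - z^{-r}), \qquad \wp(z) = -z\zeta'(z). \]
Expanding \eqref{kronecker} gives the first formula below, and the second is the addition formula of Weierstrass:
\[ \Sigma = \frac{\vartheta(\gamma\delta)}{\vartheta(\gamma)\vartheta(\delta)} - \zeta(\gamma) - \zeta(\delta), \qquad
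\wp(\delta) - \wp(\gamma) = \frac{\vartheta(\gamma\delta)\,\vartheta(\gamma/\delta)}{\vartheta(\gamma)^2\vartheta(\delta)^2}. \]
Since $\gamma/\delta = t^2$, together they yield
\begin{equation} \label{final}
t(1-y^2)T = -y\frac{\partial}{\partial y}\left( \Pi\,\frac{\zeta(\delta)-\zeta(\gamma)}{\vartheta(t^2)} - \frac{\Pi}{\vartheta(\gamma)\vartheta(\delta)} \right).
\end{equation}

\begin{proof}[Proof of Theorem \ref{forms}(b)]
Let $d = n-j > 0$.  By Lemma \ref{T} and \eqref{final}, $\sum_q v_{j,q}t^{q-n+1}$ is $c''$ times the coefficient of $p^ny^{-d}$ in the large bracket in \eqref{final}.

Setting $y=t$ in $Z$ gives $\Pi/\vartheta(t^2) = \sum_i P_i(t)p^i/(t-t^{-1})$.  The coefficient of $y^{-d}$ in $\zeta(\delta)-\zeta(\gamma)$ is $(t^d-t^{-d})\sum_{l \ge 1}p^{ld}$.  So the first term of the bracket contributes $[d]_t\sum_{l \ge 1} P_{n-ld}(t)$.  By \eqref{KY}, the second contributes $-\sum_{i \ge 1}[i]_t\,Q_{j-i}(t)$.  This is the stated formula up to the factor $c''$, which does not depend on $j$.  Taking $j=0$ and comparing with Theorem \ref{main}, we find that $c''=1$.
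\end{proof}

\end{document}
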